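# Asymptotically Exact Bosonization of Fermi Liquids in the Thermodynamic Limit

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the long-wavelength particle-hole excitations of an interacting Fermi liquid in $d\geq2$ dimensions become free bosons when the range of the interaction is large compared with the Fermi wavelength. The volume goes to infinity first, the temperature is any fixed positive multiple of the energy of the sound waves, and the Fermi surface has any smooth shape. The Landau parameters may be large and of either sign. All imaginary-time correlation functions of these excitations, and the free energy, converge to those of a quadratic bosonic hamiltonian, with a power-law bound on the error. In real time the Fermi surface becomes a Gaussian quantum field which obeys Landau's equation. For interactions confined to a shell around the Fermi surface the results hold up to the Pomeranchuk instability, and this threshold is sharp.

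## I. Introduction

The idea that a dense Fermi system behaves as a set of oscillators goes back to the 1950s. In one dimension it led from Tomonaga's sound waves to the exact solution of Mattis and Lieb [1]. In three dimensions it led to the Random Phase Approximation (RPA) [2]. Luther, Haldane, and Houghton and Marston joined the two lines by attaching bosons to every point of the Fermi surface [3].

Castro Neto and Fradkin [4] identified these bosons with displacements of the Fermi surface. They obtained a quadratic hamiltonian, and from it Landau's equation and the specific heat. Their construction replaces a commutator by its average in the Fermi sea, and the kinetic energy by an operator with the same commutators. It also assumes that the interacting state lies in the part of the Hilbert space where these replacements are allowed. Later work explained the result through the cancellation of fermion loops [5] and added nonlinear terms and further observables [6], but gave no nonperturbative bound on the error.

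Mathematical proofs of bosonization for $d>1$ are recent, and they concern repulsive density-density forces at zero temperature. On a torus of fixed size they give the correlation energy [7,8], part of the excitation spectrum [8] and the evolution of states with few bosons [9]. In the thermodynamic limit, Benedikter, Lill, Porta and Schlein proved the RPA upper bound on the ground state energy [10]. Chen, Ma and Zhao have given matching upper and lower bounds for jellium [11]. These two results concern the energy, and not the correlations or the dynamics.

For extended systems at positive temperature, the available results include the exchange correction to the free energy [12] and the mean-field dynamics [13]. Convergent expansions control correlation functions in two dimensions, but need weak coupling [14].

Here we prove the bosonic description of the state itself, in the thermodynamic limit and at coupling of order one. The scaling is that of Ref. [10], and the interaction is a Landau function with any finite number of harmonics. We obtain all multi-point functions of the displacement of the Fermi surface, its real-time dynamics, and the free energy, Eqs. (2.11)–(2.13). The limiting formulas are the expected ones [2–5]. What is new, to our knowledge, is that they are proved: at positive temperature, in infinite volume, and for anisotropic and attractive forces up to Pomeranchuk's threshold [15].

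The main difficulty is that an infinite system could contain rare droplets in which the Fermi surface is strongly deformed. A bound on the energy density does not make them rare enough. We control them in two steps. First we turn the bosonized kinetic energy into an inequality with the sharp constant, valid for deformations of any size. Then we make it local, by an operation which resets one region of the liquid and leaves the free Gibbs state exactly invariant.

Several ideas have precedents. The first step is related to the positive-density Lieb–Thirring inequality [16]. The second is related to Seiringer's localization of the relative entropy [12], which modifies the reference state, and to Ruelle's superstability estimates [17]. Our notion of convergence in real time is that of Goderis, Verbeure and Vets [18].

Section II defines the model and states the results. Sections III and IV carry out the two steps just described. Section V derives the bosons, and Section VI their thermodynamics and dynamics. We conclude in Section VII. Four appendices contain the supporting estimates.

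## II. The hamiltonian and its stability

Lengths are measured in units of the range of the interaction. Spinless fermions $\psi_x$ live on a cubic lattice of spacing $1/K$, in a periodic box of volume $V=L^d$, with $d\geq2$ and $K,L$ integers. Thus $K$ plays the role of the Fermi momentum. The dispersion, measured from the chemical potential, is

$$\epsilon(k)=Ke(p)+e_1(p),\qquad p=k/K\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d. \tag{2.1}$$

Here $e$ is smooth, the Fermi surface $\Sigma=\{e=0\}$ is not empty, and $v=\nabla e$ does not vanish on $\Sigma$. For example, $e$ may be parabolic on a ball containing the Fermi sea, in which case the lattice is only a cutoff. The term $e_1$ may depend on $K$ within a bounded set of smooth functions. It is needed only in Sec. VI A.

The density of states $N$ and the probability measure $\mu$ on $\Sigma$ are

$$N=K^{d-1}N_0,\qquad N_0=\int\frac{d^dp}{(2\pi)^d}\delta(e),\qquad d\mu=\frac{\delta(e)\,d^dp}{(2\pi)^dN_0}. \tag{2.2}$$

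We write $\langle\cdot,\cdot\rangle$ for the scalar product of $\mathfrak h=L^2(\mathbb R^d\times\Sigma,dx\,d\mu)$. The temperature $T=1/\beta>0$ is fixed, so that $T/E_F\sim1/K$. The Fermi function is $n_F$, and $\gamma=n_F(\epsilon)$. The Gibbs state of $H_0=\psi^\dagger\epsilon\psi$ on Fock space is $\rho_0$.

A Schwartz function $g(x,p)=\sum_{l\in\mathbb Z^d}g_l(x)e^{il\cdot p}$, periodized in $x$, defines the one-particle operator

$$(\mathrm{Op}\,g\,\phi)(x)=\sum_lg_l(x)\,\phi(x+l/K). \tag{2.3}$$

We call $G$ *local, with symbol* $g$, if $G=\mathrm{Op}(g+K^{-1}g')$ with $g,g'$ in bounded subsets of Schwartz space that do not depend on $K$ or $L$. Translating the symbols by $x$ gives a local operator *centered at* $x$. The fluctuation field is

$$\Phi(G)=N^{-1/2}\left(\psi^\dagger G\psi-\mathrm{tr}\,G\gamma\right). \tag{2.4}$$

For real $g$ we write $\Phi(g)$ when $G$ is the hermitian part of $\mathrm{Op}\,g$. This is the operator $n_{\vec q}(\vec k)$ of Ref. [4], smeared and normalized.

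Let $y_a(p)$ be finitely many smooth real functions, orthonormal in $L^2(\Sigma,\mu)$. Let $\chi\geq0$ be smooth and supported in the unit ball, with $\int\chi=1$. Let $G_{a,x}$ be the hermitian part of $\mathrm{Op}[\chi(\cdot-x)y_a]$, and $\Phi_{a,x}=\Phi(G_{a,x})$. The hamiltonian is

$$H=H_0+U,\qquad U=\frac12\sum_aF_a\int dx\,\Phi_{a,x}^2 . \tag{2.5}$$

It has the form of Eqs. (5.1)–(5.2) of Ref. [4], with the Hartree term subtracted. The real numbers $F_a$ are the Landau parameters, and the Landau function is

$$F_q(p,p')=|\hat\chi(q)|^2\sum_aF_a\,y_a(p)\,y_a(p'). \tag{2.6}$$

It defines a translation invariant operator $F$ on $\mathfrak h$. The choice $y=1$ gives an ordinary pair potential. The Gibbs state of $H$ is $\rho$, its averages are $\langle\cdots\rangle$, and $O(z)=e^{zH}Oe^{-zH}$.

Pomeranchuk's condition $F_a>-1$ concerns small deformations, and we also need stability against large ones. The energy which a classical Fermi sea gains in a field $h(p)$, beyond first order, is

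$$P_0(h)=\frac1{N_0}\int_{eh<0}\frac{d^dp}{(2\pi)^d}\,(|h|-|e|)_+ . \tag{2.7}$$

For small $h$ it approaches $\frac12\int h^2d\mu$. Let $\kappa\geq1$ be the smallest constant such that $P_0(h)\leq\frac\kappa2\int h^2d\mu$ for all $h$ in the span of the $y_a$ with $F_a<0$. Our only assumption on the couplings is

$$\kappa F_a>-1\quad\text{for all }a. \tag{2.8}$$

Repulsive couplings are therefore unrestricted.

Suppose, as in Ref. [4], that the interaction acts in a shell. That is, extend the $y_a$ from $\Sigma$ along the normals and multiply them by a common cutoff with values in $[0,1]$, equal to one on $\Sigma$ and supported in $|e|\leq D_0$. Integrating (2.7) along the normals gives $\kappa\leq1+CD_0$. Hence *any parameters $F_a>-1$ satisfy (2.8) for a sufficiently small $D_0$, independent of $K$.*

The bosonic theory has a real field $u(x,p)$ on $\mathbb R^d\times\Sigma$, with

$$[u(g),u(g')]=\langle g,\Omega g'\rangle,\qquad H_B=\tfrac12\langle u,Ju\rangle,\qquad\Omega=-iv\cdot\nabla_x,\quad J=1+F. \tag{2.9}$$

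By (2.8), $J$ is strictly positive. With $\mathcal E=J^{1/2}\Omega J^{1/2}$, the thermal two-point function for $0\leq\mathrm{Re}\,z\leq\beta$ is

$$D(g,g';z)=\Big\langle g,\;J^{-1/2}\frac{\mathcal E\,e^{-z\mathcal E}}{1-e^{-\beta\mathcal E}}J^{-1/2}g'\Big\rangle . \tag{2.10}$$

Throughout the paper $K$ is large and $L\geq L_0(K)$, so that the thermodynamic limit comes first. Constants never depend on $K$ or $L$. They are uniform when $T$ and the $F_a$ vary in compact sets on which our assumptions hold.

*Assume (2.8), and let $g_1,\dots,g_n$ be real Schwartz functions. Then, uniformly for $\beta\geq\tau_1\geq\dots\geq\tau_n\geq0$,*

$$\langle\Phi(g_1,\tau_1)\cdots\Phi(g_n,\tau_n)\rangle=\sum_{\rm pairings}\ \prod_{(j<l)}D(g_j,g_l;\tau_j-\tau_l)+O(K^{-1/4}). \tag{2.11}$$

*The grand canonical free energies per volume of $H$ and $H_0$ satisfy $f=f_0+f_B+O(K^{-1/4})$, where*

$$f_B=\frac T2\sum_{\nu\in2\pi T\mathbb Z}\int\frac{d^dq}{(2\pi)^d}\ln\Big|\det\nolimits_{L^2(\Sigma)}\Big(1+F_q\,\frac{v\cdot q}{v\cdot q-i\nu}\Big)\Big| \tag{2.12}$$

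*and the fraction is one at $\nu=0$. For arbitrary real times $t_j$, as $K\to\infty$,*

$$\big\langle e^{i\Phi(g_1,it_1)}\cdots e^{i\Phi(g_n,it_n)}\big\rangle\to\exp\Big[-\frac12\sum_jD(g_j,g_j;0)-\sum_{j<l}D(g_j,g_l;it_j-it_l)\Big]. \tag{2.13}$$

*If instead some $F_a<-1$, then $f-f_0\leq-cN$ with $c>0$, and (2.12) fails.*

Below, $\sigma$ is any density matrix commuting with the particle number, and $S(\sigma|\sigma')=\mathrm{Tr}\,\sigma(\ln\sigma-\ln\sigma')$. We use three standard facts. When $\sigma'$ is a Gibbs state, $TS(\sigma|\sigma')$ is the excess free energy of $\sigma$. The entropy is subadditive. The relative entropy does not increase under completely positive trace-preserving maps [19].

## III. The stiffness of the Fermi surface

In this section we show that the kinetic energy dominates its bosonized form. The free energy gained by the free gas in a one-body field $G$, beyond first order, is

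$$P(G)=T\,\mathrm{tr}\big[\ln(1+e^{-\beta(\epsilon+G)})-\ln(1+e^{-\beta\epsilon})\big]+\mathrm{tr}\,G\gamma . \tag{3.1}$$

For a real symbol define

$$\|g\|_*^2=\int dx\,\sup_{t\neq0}\,2t^{-2}P_0\big(t\,g(x,\cdot)\big). \tag{3.2}$$

This is a seminorm, because $P_0$ is convex. The limit $t\to0$ gives $\|g\|_*\geq\|g\|_{\mathfrak h}$. Since $\{|e|\leq t\}$ has volume at most $Ct$, we also have $\|g\|_*^2\leq C\int dx\,\sup_p|g|^2$.

In Appendix B we prove that, for hermitian local $G$ with symbol $g$,

$$P(AG)\leq\tfrac12NA^2\big(\|g\|_*^2+o(1)\big)\qquad(K\to\infty), \tag{3.3}$$

uniformly in the amplitude $A>0$ and on bounded sets of symbols. We need the following many-body version.

*Let $G_j$ be finitely many hermitian local operators whose symbols satisfy $\|\sum\xi_jg_j\|_*^2\leq\theta_0|\xi|^2$ for all real $\xi$, and let $\theta>\theta_0$. Then every state satisfies*

$$\frac12\sum_j\langle\Phi(G_j)^2\rangle_\sigma\leq\theta\,TS(\sigma|\rho_0)+C. \tag{3.4}$$

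To prove it, put $\Lambda=K^dN^{-1/2}$, and let $M$ denote any operator $K^{-d}\psi^\dagger G\psi$ with $G$ local. Since $\|\psi^\dagger G\psi\|\leq\|G\|_1$, Appendix A gives

$$\|M\|\leq C,\quad\|\Phi\|\leq C\Lambda,\quad[\Phi,\Phi']=M,\quad[\Phi,M]=\Lambda^{-1}M',\quad[H_0,\Phi(G)]=\Phi([\epsilon,G]), \tag{3.5}$$

where $[\epsilon,G]$ is again local. By rescaling we may take $\theta=1$. With $\Phi_j=\Phi(G_j)$ and independent standard Gaussian variables $\xi_j$, set

$$Z_t=\mathbb E\,\mathrm{Tr}\,e^{-\mathcal H_t},\qquad\mathcal H_t=\beta H_0-\frac{t\beta}2\sum_j\Phi_j^2-\sqrt{(1-t)\beta}\sum_j\xi_j\Phi_j . \tag{3.6}$$

Gaussian integration by parts gives

$$\frac{dZ_t}{dt}=\frac\beta2\sum_j\mathbb E\Big\{\mathrm{Tr}\,e^{-\mathcal H_t}\,\big[\langle\Phi_j^2\rangle_t-(\Phi_j,\Phi_j)_t\big]\Big\}, \tag{3.7}$$

where $\langle\cdot\rangle_t$ and $(\cdot,\cdot)_t$ are the average and the Duhamel product for $\mathcal H_t$. The square bracket is at most $\frac1{12}\langle[\Phi_j,[\mathcal H_t,\Phi_j]]\rangle_t$. This familiar bound [20] is the inequality $\frac x2\coth\frac x2\leq1+\frac{x^2}{12}$ in the eigenbasis of $\mathcal H_t$.

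By (3.5), the first two terms of $\mathcal H_t$ contribute bounded operators to the double commutator. The third contributes terms $\xi_l\Lambda^{-1}M$. A second integration by parts replaces $\xi_l$ by an insertion of $\Phi_l$, whose norm is at most $C\Lambda$. Therefore $dZ_t/dt\leq CZ_t$.

At $t=0$ the problem is a one-body problem, and (3.3) gives

$$\frac{Z_{t=0}}{\mathrm{Tr}\,e^{-\beta H_0}}=\mathbb E\exp\Big[\beta P\Big(-\frac{\sum_j\xi_jG_j}{\sqrt{\beta N}}\Big)\Big]\leq\mathbb E\,e^{(\theta_0+o(1))|\xi|^2/2}\leq C. \tag{3.8}$$

Thus $Z_{t=1}\leq C\,\mathrm{Tr}\,e^{-\beta H_0}$, which is (3.4) by the variational principle.

## IV. Local stability of the interacting liquid

For $\sigma=\rho$ the right side of (3.4) may grow with the volume. We now replace the free reference state by the interacting one.

*Under (2.8), for every hermitian local $G$, with any center, and every state $\sigma$,*

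$$\langle\Phi(G)^2\rangle_\sigma\leq C\,\big[1+S(\sigma|\rho)\big]. \tag{4.1}$$

We select a cell around a point $z$ with the function

$$w_z=\frac1{1+\delta+Y_z},\qquad Y_z(x)=\sum_{i=1}^d\Big[\frac L{\pi r}\sin\frac{\pi(x_i-z_i)}L\Big]^{2m},\qquad\delta=\frac1m . \tag{4.2}$$

The cell is $\mathcal C_z=\{Y_z\leq\delta\}$, and on it $w_z\geq1-2\delta$. We choose $m$ large, and then $r$ large, both independent of $K$. In this section $C_0$ denotes constants independent of $m$ and $r$, while $C$ may depend on them. Appendix C proves three properties.

(a) Multiplication by $w_z/w_z(x)$ or by its inverse preserves local operators centered at $x$, uniformly in $x$ and $z$. Over a unit distance, $w_z$ and $1-w_z$ change by at most a factor of two.

(b) The integral of $w_z$ outside $\mathcal C_z$ is at most $\eta_m|\mathcal C_z|$, where $\eta_m\to0$.

(c) For $\Gamma=\gamma$ and $\Gamma=1-\gamma$, the hermitian part of $\Gamma^{1/2}w_z^{-1}\Gamma^{-1/2}$ is at least one.

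Property (c) lets us split the fermions into two species, outside and inside the cell, without disturbing the free equilibrium. Write $w=w_z$, $\bar w=1-w$, and $R(\phi,\phi')=\bar w\phi+w\phi'$. With $\tilde w=\Gamma^{1/2}w\Gamma^{-1/2}$, property (c) says $\tilde w+\tilde w^\dagger\geq2\tilde w\tilde w^\dagger$. This is the same as

$$(1-\tilde w)(1-\tilde w)^\dagger+\tilde w\tilde w^\dagger\leq1,\qquad\text{or}\qquad R^\dagger\Gamma R\leq\Gamma\oplus\Gamma . \tag{4.3}$$

Using both values of $\Gamma$, the operator $\hat B=\gamma\oplus\gamma-R^\dagger\gamma R$ satisfies $0\leq\hat B\leq1-R^\dagger R$.

Now form the canonical fields $R^\dagger\psi+(1-R^\dagger R)^{1/2}\psi_{\rm aux}$. By the last inequality, the auxiliary fermions can be put in a gauge invariant quasi-free state in which the second term has one-particle density matrix $\hat B$. This defines a completely positive trace-preserving map from states of one species to states of two. It sends $\rho_0$ *exactly* to $\rho_0\otimes\rho_0$.

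Let $\sigma_z^{\rm out}$ and $\sigma_z^{\rm in}$ be the marginals of the image of $\sigma$, and put $s(z)=TS(\sigma_z^{\rm in}|\rho_0)$. Monotonicity and subadditivity give

$$TS(\sigma|\rho_0)\geq TS(\sigma_z^{\rm out}|\rho_0)+s(z).$$

The interacting free energy of $\sigma_z^{\rm out}$ is at least that of $\rho$. Consequently

$$TS(\sigma|\rho)\geq s(z)+\langle U\rangle_\sigma-\langle U\rangle_{\sigma_z^{\rm out}} . \tag{4.4}$$

Next we compute how the fluctuations transform. Let $\sigma'$ be either marginal, and let $\varphi=\bar w$ or $w$ be its multiplier. Write $\gamma+\Delta$ for the one-particle density matrix of $\sigma$, so that $\sigma'$ has $\gamma+\varphi\Delta\varphi$. With $B=\gamma-\varphi\gamma\varphi$, Wick's theorem for the auxiliary fermions gives

$$\langle\Phi(G)^2\rangle_{\sigma'}=\langle\Phi(\varphi G\varphi)^2\rangle_\sigma+\langle\Phi(G)^2-\Phi(\varphi G\varphi)^2\rangle_{\rho_0}+\frac1N\mathrm{tr}\big[\Delta\,\varphi G(1-\varphi^2-2B)G\varphi\big]. \tag{4.5}$$

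In the trace, $1-\varphi^2$ comes from normal ordering the two squares, and $2B$ from the two exchange contractions. The constant term is fixed by taking $\sigma=\rho_0$. Free variances of local operators are bounded, by (A3).

To bound the trace, recall that quasi-free states maximize the entropy at a given one-particle density matrix. Klein's inequality, applied to $a\ln\frac ab+(1-a)\ln\frac{1-a}{1-b}\geq2(a-b)^2$, then gives

$$2\|w_x\Delta w_x\|_2^2\leq\beta s(x). \tag{4.6}$$

A local operator has Hilbert–Schmidt norm at most $CK^{d/2}$, and $K^{d/2}\leq CN$ because $d\geq2$.

First apply (4.5) to the inner state and to $w_z^{-1}Gw_z^{-1}$, with $G$ centered in $\mathcal C_z$. By (a) and (4.6),

$$\langle\Phi(G)^2\rangle_\sigma\leq\langle\Phi(w_z^{-1}Gw_z^{-1})^2\rangle_{\sigma_z^{\rm in}}+C\sqrt{1+s(z)} . \tag{4.7}$$

Then apply (4.5) to the outer state and to $G=G_{a,x}$, for any $x$. Here $1-\bar w^2=w(2-w)$ and $B=w\gamma+\bar w\gamma w$. Every term of the trace thus has a factor $w$ next to a factor $G$, which by (a) produces the number $w_z(x)$. Likewise $G-\bar wG\bar w$ is $w_z(x)$ times a local operator. Inserting $w_xw_x^{-1}$ on both sides of $\Delta$ and using (4.6), we get

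$$\big|\langle\Phi_{a,x}^2\rangle_{\sigma_z^{\rm out}}-\langle\Phi(\bar wG_{a,x}\bar w)^2\rangle_\sigma\big|\leq C\,w_z(x)\sqrt{1+s(x)} . \tag{4.8}$$

Two local quantities will appear. One is the attractive energy density,

$$U_-(x)=\frac12\sum_{F_a<0}|F_a|\langle\Phi_{a,x}^2\rangle_\sigma .$$

The other is $Q(x)$, the supremum of $\langle\Phi(G)^2\rangle_\sigma$ over all $a$ and $z$ and the three operators

$$G_{a,x},\qquad\frac{G_{a,x}-\bar w_zG_{a,x}\bar w_z}{w_z(x)},\qquad\frac{\bar w_zG_{a,x}\bar w_z}{\bar w_z(x)} .$$

By (a), their symbols are bounded by $C_0$ and supported within unit distance of $x$.

Fix $\theta<1$ larger than $\kappa|F_a|$ for every negative $F_a$. Take a grid of small spacing $\ell$, with points $x_j\in\mathcal C_z$. Apply (3.4) in the state $\sigma_z^{\rm in}$ to the operators

$$|F_a|^{1/2}\ell^{d/2}\,w_z^{-1}G_{a,x_j}w_z^{-1},\qquad F_a<0 .$$

By the definition of $\kappa$ and the Schwarz inequality, we may take

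$$\theta_0=\kappa\max_{F_a<0}|F_a|\;(1+C_0\delta)\,\sup_x\sum_j\ell^d\chi(x-x_j),$$

and this is less than $\theta$ for small $\ell$ and $\delta$. We use (4.7) and average over translations of the grid. The same argument applies to $Q$, with a unit grid and with operators that nearly attain $Q(x_j)$. The results are

$$\int_{\mathcal C_z}U_-\leq\theta s(z)+C\sqrt{1+s(z)},\qquad\int_{\mathcal C_z}Q\leq C_0s(z)+C\sqrt{1+s(z)} . \tag{4.9}$$

We can now estimate the change of the interaction energy density in (4.4), up to the error (4.8). Inside the cell it is at least $-U_--C_0\delta Q$. Outside it is at least $-C_0w_zQ$, by the Schwarz inequality applied to a difference of two squares. Therefore

$$TS(\sigma|\rho)\geq(1-\theta-C_0\delta)s(z)-C_0\int_{x\notin\mathcal C_z}w_zQ-C\sqrt{1+s(z)}-C\int w_z\sqrt{1+s} . \tag{4.10}$$

It remains to average over the position of the cell. Take $\varpi(z)=(1+|z-x_0|/r_1)^{-d-1}$, where $x_0$ is the center of $G$ in (4.1). Then $\varpi(z)/\varpi(x)\leq(1+|z-x|/r_1)^{d+1}$. So for $2m>2d+1$ and $r_1$ large,

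$$\tfrac12\|h\|_1\,\varpi\leq h*\varpi\leq2\|h\|_1\,\varpi$$

when $h$ is $w_0$, or its restriction to the complement of $\mathcal C_0$, or the indicator of $\mathcal C_0$. Property (b) now gives

$$\int dz\,\varpi(z)\int_{x\notin\mathcal C_z}w_zQ\leq4\eta_m\int dz\,\varpi(z)\int_{\mathcal C_z}Q . \tag{4.11}$$

Integrate (4.10) against $\varpi$, and use (4.11) and (4.9). For large $m$ the coefficient of $\int\varpi s$ is at least $(1-\theta)/2$. The square roots are absorbed by Young's inequality, and we obtain

$$\int\varpi\,s\leq C[1+S(\sigma|\rho)].$$

Finally, (4.7) and (3.4) give $\langle\Phi(G)^2\rangle_\sigma\leq C[1+s(z)]$ for every $|z-x_0|\leq1$. Averaging over these $z$ proves (4.1).

## V. Bosonization

The bound (4.1) takes the place of the restricted Hilbert space. In Appendix D we show that it has two consequences.

First, every time-ordered average of a fixed number of factors $\Phi(G)$, $e^{i\Phi(G)}$, $\psi(\phi)$ and $\psi^\dagger(\phi)$, with $\|\phi\|\leq1$, is bounded. The bound is uniform in the times, the centers and the orbitals $\phi$. Second, averages of factors of the first two kinds are uniformly Lipschitz in the times, as long as the order is unchanged.

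We now use the equations of motion. Let $X$ be a product of factors $B_j(\tau_j)$ at distinct times in $[0,\beta)$, each of them $\Phi(g_j)$ or $W_j=e^{i\Phi(g_j)}$. Time ordering is denoted by $\mathcal T$. The free propagator $\mathcal G(\tau)$ equals $e^{-\tau\epsilon}(1-\gamma)$ for $0<\tau<\beta$ and is antiperiodic, so that it inverts $\partial_\tau+\epsilon$.

For an even operator $B$ define a column, a row and a matrix by

$$\partial B=[\psi,B],\qquad\bar\partial B=[B,\psi^\dagger],\qquad(\partial\bar\partial B)_{xx'}=\{[\psi_x,B],\psi^\dagger_{x'}\}. \tag{5.1}$$

It is convenient to treat the interaction as a continuum of further factors. Thus a sum over $i$ runs over the labels $j$ and also integrates over a time $\tau_i\in[0,\beta)$, with $B_i=-U$. A subscript $i$ on $X$ removes the factor $B_i$ if it is one of the original ones.

Apply $\partial_\tau+\epsilon$ to $\langle\mathcal T\psi(\tau)\psi^\dagger(\tau')X\rangle$. The jump at $\tau'$ gives $\delta(\tau-\tau')\langle\mathcal TX\rangle$. The other jumps and the interaction replace $\psi$ by $\partial B_i$. Invert with $\mathcal G$, and treat $\psi^\dagger(\tau')$ in the same way in each term containing $\partial B_i$. This field meets either $\partial B_i$ or another factor $B_{i'}$. As $\tau'\downarrow\tau$, the first term cancels the subtraction in (2.4). We obtain the exact identity

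$$\begin{aligned}\langle\mathcal T\Phi(G,\tau)X\rangle={}&-N^{-1/2}\sum_i\mathrm{tr}\big[G\,\mathcal G(\tau-\tau_i)\,\langle\mathcal T(\partial\bar\partial B_i)X_i\rangle\,\mathcal G(\tau_i-\tau)\big]\\&-N^{-1/2}\sum_{i\neq i'}\mathrm{tr}\big[G\,\mathcal G(\tau-\tau_i)\,\langle\mathcal T(\partial B_i)(\bar\partial B_{i'})X_{ii'}\rangle\,\mathcal G(\tau_{i'}-\tau)\big].\end{aligned} \tag{5.2}$$

The vertices are explicit. Put $E_j=e^{iG_j/\sqrt N}-1$, $\alpha=(a,x)$, $\int_\alpha=\sum_aF_a\int dx$, and $O\circ O'=\frac12\{O,O'\}$. Then

$$\begin{aligned}\partial\Phi_j&=N^{-1/2}G_j\psi,&\partial\bar\partial\Phi_j&=N^{-1/2}G_j,\\\partial W_j&=W_jE_j\psi,&(\partial\bar\partial W_j)_{xx'}&=W_j\big[(E_j)_{xx'}+(\psi^\dagger E_j^\dagger)_{x'}(E_j\psi)_x\big],\\\partial U&=N^{-1/2}\!\int_\alpha\Phi_\alpha\circ G_\alpha\psi,&(\partial\bar\partial U)_{xx'}&=\int_\alpha\Big[\frac{\Phi_\alpha(G_\alpha)_{xx'}}{\sqrt N}+\frac{\frac12(G_\alpha^2)_{xx'}-(\psi^\dagger G_\alpha)_{x'}(G_\alpha\psi)_x}N\Big].\end{aligned} \tag{5.3}$$

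The rows $\bar\partial\Phi_j$ and $\bar\partial U$ are the adjoints of the columns, and $\bar\partial W_j=-W_j\psi^\dagger E_j^\dagger$.

We keep the terms of order $N^{-1/2}$ in $\partial\bar\partial B_i$, with $E_j$ replaced by $iG_j/\sqrt N$. Every other term of (5.2) carries a factor $N^{-3/2}$ and contains an operator $G'\mathcal G(\tau_{i'}-\tau)G\mathcal G(\tau-\tau_i)G''$, possibly multiplied by bounded one-particle operators. This operator is either traced or placed between $\psi^\dagger$ and $\psi$. If $G'$, $G$, $G''$ are centered at $x'$, $x$, $x''$, Appendix A gives

$$\|G'\mathcal G(\tau')G\mathcal G(\tau'')G''\|_1\leq\frac{CN\,\zeta(\tau')\,\zeta(\tau'')}{(1+|x-x'|)^{d+1}(1+|x-x''|)^{d+1}},\qquad\zeta(\tau)^2=\frac1{\mathrm{dist}(\tau,\beta\mathbb Z)+1/K}. \tag{5.4}$$

Expand the operator in singular vectors. Each resulting average is bounded, by Appendix D. So the discarded terms add up to at most

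$$\mathcal R(\tau)=CK^{-1/2}\Big[\ln K+\sum_j\zeta(\tau-\tau_j)^2\Big], \tag{5.5}$$

wherever $G$ is centered.

The terms we kept contain the free bubble. By (A4), it can be replaced, within the same error, by the function $\Pi(g,g';\tau)$ obtained from (2.10) at $F=0$. We extend $\Pi$ and $D$ periodically in $\tau$. Let $X_j'=X_j$ if $B_j=\Phi_j$, and $X_j'=iX$ if $B_j=W_j$. Then

$$\langle\mathcal T\Phi(g,\tau)X\rangle=\sum_j\Pi(g,g_j;\tau-\tau_j)\langle\mathcal TX_j'\rangle-\int_\alpha\int_0^\beta d\tau'\,\Pi(g,g_\alpha;\tau-\tau')\langle\mathcal T\Phi_\alpha(\tau')X\rangle+O(\mathcal R). \tag{5.6}$$

For $g=g_\alpha$ this is a closed convolution equation for a bounded function of $x$ and $\tau$. Periodic images play no role as $L\to\infty$. The Fourier multiplier of the equation is the finite matrix $1+\hat\Pi F$, with $F=\mathrm{diag}(F_a)$ and

$$\hat\Pi_{ab}(q,\nu)=|\hat\chi(q)|^2\int d\mu\;y_a\frac{v\cdot q}{v\cdot q-i\nu}y_b . \tag{5.7}$$

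At $\nu=0$ this matrix is invertible because $1+F_q>0$. At $\nu\neq0$ it is invertible because $(1+F_q)\,v\cdot q$ is similar to a hermitian operator and cannot have the eigenvalue $i\nu$.

Moreover, $(1+\hat\Pi F)^{-1}-1+\hat\Pi F$ is a Schwartz function of $q$ of size $O(\nu^{-2})$. The inverse is therefore the identity plus a kernel which is bounded in $\tau$ and decays rapidly in $x$. It maps errors $O(\mathcal R)$ to errors $O(\mathcal R)$.

In frequency space $\Pi=(\Omega-i\nu)^{-1}\Omega$ and $D=(\Omega J-i\nu)^{-1}\Omega$, with the values $1$ and $J^{-1}$ at $\nu=0$. Hence $D=\Pi-\Pi FD$, and the solution of (5.6) is

$$\langle\mathcal T\Phi(g,\tau)X\rangle=\sum_jD(g,g_j;\tau-\tau_j)\,\langle\mathcal TX_j'\rangle+O(\mathcal R). \tag{5.8}$$

If all times are separated by $K^{-1/4}$, then $\mathcal R=O(K^{-1/4})$. Any ordered set of times can be brought to this form by shifts of order $K^{-1/4}$, and both sides are Lipschitz. So (5.8) holds with error $O(K^{-1/4})$ for all ordered times, including coincident ones.

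When all factors are fields, (5.8) is Wick's recursion, and induction gives (2.11).

When all factors are exponentials, let $\mathcal W(\lambda)=\langle\mathcal T\prod_je^{i\lambda\Phi(g_j,\tau_j)}\rangle$. Equation (5.8) gives

$$\frac{d\mathcal W}{d\lambda}=-\lambda\Big[\sum_jD(g_j,g_j;0)+2\sum_{j<l}D(g_j,g_l;\tau_j-\tau_l)\Big]\mathcal W+O(K^{-1/4}). \tag{5.9}$$

Integrating from $0$ to $1$ gives the imaginary-time version of (2.13).

## VI. Properties of the Fermi liquid

### A. Free energy and specific heat

Condition (2.8) holds uniformly along the path $\lambda F_a$, $0\leq\lambda\leq1$. Equation (2.11) at equal times therefore gives

$$\frac{df}{d\lambda}=\frac{\langle U\rangle_\lambda}V=\frac T2\sum_\nu\int\frac{d^dq}{(2\pi)^d}\,\mathrm{Re}\,\mathrm{tr}\big[(1+\lambda\hat\Pi F)^{-1}\hat\Pi F\big]+O(K^{-1/4}). \tag{6.1}$$

The sum converges absolutely, since its terms are $O(\nu^{-2})$. Integration over $\lambda$ proves (2.12).

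Suppose instead that $F_a<-1$, and take as a trial state the free Gibbs state of $\epsilon+y_a$. By (A1), its free energy for $H_0$ exceeds $f_0$ by $N(\frac12+o(1))$. It has $\langle\Phi_{b,x}\rangle=-N^{1/2}(\delta_{ab}+o(1))$, and bounded variances. Thus

$$f-f_0\leq\tfrac12N\,\big(1+F_a+o(1)\big),$$

which is the last statement of Sec. II.

The subtraction in (2.4) depends on $T$. To discuss the specific heat we want a hamiltonian which does not. Take $e_1=0$, and in $\Phi_{a,x}$ subtract instead the zero-temperature value $\int_{e<0}y_a\,d^dk/(2\pi)^d$. Put $\epsilon_h=\epsilon+\sum_ah_ay_a$. For $|h|\leq1$, (A1) gives

$$r_a(h)\equiv\frac1N\int\frac{d^dk}{(2\pi)^d}\,y_a\big[n_F(\epsilon_h)-1_{e<0}\big]=-h_a+O(1/K). \tag{6.2}$$

Since $1+F_a>0$, Brouwer's theorem gives a solution $h=O(1/K)$ of the Hartree equations $h_a=F_ar_a(h)$.

Expand the squares in $U$ around the free state of $\epsilon_h$. Up to a constant, and to errors per volume smaller than any power of $1/K$, the result is (2.5) with $e_1=\sum_ah_ay_a$. Hence $f=f_H+f_B+O(K^{-1/4})$, where the Hartree free energy is

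$$f_H=f_0+N\int_0^1h\cdot r(\lambda h)\,d\lambda-\tfrac12N\,h\cdot r(h)=f_0+O(K^{d-3}). \tag{6.3}$$

In two dimensions the Hartree correction is negligible, and the Sommerfeld expansion gives

$$f(T)=f_0(0)-\frac{\pi^2}6NT^2+f_B(T)+O(K^{-1/4}). \tag{6.4}$$

It follows that

$$\frac{C_V}V=\frac{\pi^2}3NT-Tf_B''(T)+O(K^{-1/4}) \tag{6.5}$$

at fixed chemical potential, after averaging against any smooth function with compact support in $T>0$. The first term is Eq. (6.25) of Ref. [4]. The second is the correction due to the interaction, to all orders in the Landau parameters.

### B. Real time and Landau's equation

Consider $\langle W_1(z_1)\cdots W_n(z_n)\rangle$ in the tube $\beta\geq\mathrm{Re}\,z_1\geq\dots\geq\mathrm{Re}\,z_n\geq0$. It is analytic, and by Hölder's inequality it is bounded by one. By (5.9) and Vitali's theorem it converges to the Gaussian expression in the interior. To reach the boundary we need a uniform Lipschitz bound in real time.

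Equation (D1) and the bound (4.1) give $\langle\dot\Phi^\dagger\dot\Phi\rangle_\sigma\leq C[1+S(\sigma|\rho)]$, where $\dot\Phi=[H,\Phi]$. Since $[\Phi,\dot\Phi]$ is bounded, $[H,W]=W(i\dot\Phi+O(1))$, so $[H,W]$ obeys the same bound. So does $[H,W](it)$, because $\rho$ is stationary.

Let $\mathcal U_j=W_j(it_j)\cdots W_n(it_n)$, $\sigma_j=\mathcal U_j\rho\,\mathcal U_j^\dagger$, and $c_j=\|[H,W_j(it_j)]\,\mathcal U_{j+1}\rho^{1/2}\|_2$. Then

$$c_j^2\leq C\big[1+S(\sigma_{j+1}|\rho)\big],\qquad S(\sigma_j|\rho)=\beta\langle\mathcal U_j^\dagger[H,\mathcal U_j]\rangle\leq\beta\sum_{l\geq j}c_l . \tag{6.6}$$

Starting from $\sigma_{n+1}=\rho$, induction bounds all the $c_j$. These in turn bound the derivatives with respect to the $t_j$.

Now put $z_j=it_j+(n-j)z$, with $z$ in the strip $0\leq\mathrm{Re}\,z\leq\beta/n$. The correlation function is bounded in the strip and uniformly Lipschitz on the imaginary axis. By the Poisson formula, its values at $z=0$ and at a small $z=\eta>0$ differ by at most $C\eta\ln(1/\eta)$. Letting $K\to\infty$ and then $\eta\to0$ proves (2.13).

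This result includes the motion of coherent states. Prepare the state $e^{i\Phi(\phi)}\rho\,e^{-i\Phi(\phi)}$, with $\phi(x,p)$ a real Schwartz function, and evolve it with the full hamiltonian. By (2.13) with three factors, the distribution of $\Phi(g)$ at time $t$ tends to a Gaussian with variance $D(g,g;0)$ and mean

$$i\langle g,e^{-it\Omega J}\Omega\phi\rangle=\langle g,u_t\rangle .$$

The means converge as well, because (4.1) and (6.6) bound the second moments. The function $u_t$ solves

$$\partial_tu+v\cdot\nabla_x\,(u+Fu)=0,\qquad u_0=v\cdot\nabla_x\phi . \tag{6.7}$$

This is Landau's equation, Eq. (6.36) of Ref. [4], now obtained from the dynamics of the fermions.

### C. The spectrum of the fluctuations

The function $\langle\Phi(g,z)\Phi(g)\rangle$ and its derivative are bounded in the strip $0\leq\mathrm{Re}\,z\leq\beta$, by the Schwarz inequality and the bounds above. It therefore converges in real time too. Its Fourier transform, the dynamical structure factor, converges weakly to that of (2.10).

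As an example, take $d=2$, a circular Fermi surface with $|v|=1$, and one repulsive harmonic $y=1$. At wave vector $q$ the spectrum of $\mathcal E$ consists of the continuum $[-|q|,|q|]$ and the zero sound frequencies

$$\pm|q|\,\frac{1+F_q}{\sqrt{1+2F_q}},\qquad F_q=F_0|\hat\chi(q)|^2 .$$

These known modes [4] carry all the spectral weight of the interacting fermions in the limit.

## VII. Conclusions

We have proved that the quadratic hamiltonian of the Fermi surface is the exact limit of an interacting Fermi system in infinite volume. It gives the correlations of all orders, the free energy and the real-time dynamics. No curvature of the Fermi surface and no weak coupling are needed.

The assumption that the state stays close to the Fermi sea has been replaced by the inequality (4.1). For interactions in a thin enough shell, this inequality follows from Pomeranchuk's condition alone.

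The constants are not uniform as $T\to0$, and real times are held fixed as $K\to\infty$. The results therefore do not address the ground state, where pairing can intervene, or the long times at which collisions matter. They do not include the Coulomb force, and so they do not contain the energy theorem of Ref. [11]. We do not expect the exponent $1/4$ to be optimal.

## Appendix A: Local operators and the free bubble

The product and the adjoint of operators (2.3) have the coefficients

$$\sum_{l'}g_{l'}(x)\,g'_{l-l'}(x+l'/K)\qquad\text{and}\qquad\bar g_{-l}(x+l/K).$$

By Taylor's formula, products and adjoints of local operators are local, and their symbols multiply or are conjugated. A hermitian local operator can thus be given a real symbol. For the same reason $K[G,G']$ and $[\epsilon,G]$ are local. For operators with different centers, the seminorms of $GG'$ and $K[G,G']$ decay faster than any power of the distance.

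From (2.3), $\|G\|\leq C$ and $\|G\|_1\leq\sum_{l,x}|g_l(x)|\leq CK^d$. For any integer $j$, an operator centered at $x$ can be written as $\vartheta_x\tilde G\vartheta_x$, with $\vartheta_x=(1+|\cdot-x|)^{-j}$ and $\|\tilde G\|\leq C$.

As $L\to\infty$, momentum sums become integrals. If $|\Psi(E,p)|+|\nabla_p\Psi(E,p)|\leq(1+|E|)^{-3}$, then

$$\frac1N\int\frac{d^dk}{(2\pi)^d}\Psi(\epsilon(k),k/K)=\int dE\int d\mu\,\Psi+O(1/K). \tag{A1}$$

Indeed, near $\Sigma$ we can use $E=\epsilon$ and the projection on $\Sigma$ as coordinates. The point $p$ and the Jacobian then differ from their values on $\Sigma$ by $O((1+|E|)/K)$. The rest of the Brillouin zone contributes $O(K^{-2})$.

Every $k$-derivative of $\mathcal G(\tau)$ is bounded by $Ce^{-s|\epsilon|}$, where $s=\mathrm{dist}(\tau,\beta\mathbb Z)$. Parseval's formula gives

$$\sum_x(1+|x|)^{2j}|\mathcal G(\tau,x)|^2\leq C\int d^dp\,e^{-2sK|e|}\leq\frac C{1+sK}.$$

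Summing over the second lattice point, for $j>d$,

$$\|\vartheta_{x'}\mathcal G(\tau)\vartheta_x\|_2^2\leq CN\zeta(\tau)^2(1+|x-x'|)^{-2j}. \tag{A2}$$

The product of two such bounds gives (5.4).

The free bubble is $\Pi_K=-N^{-1}\mathrm{tr}[G\mathcal G(\tau)G'\mathcal G(-\tau)]$. For hermitian $G,G'$ and $0<\tau<\beta$, it equals

$$\frac1N\int\frac{d^dq\,d^dk}{(2\pi)^{2d}}\,\overline{\hat g(q,p)}\,\hat g'(q,p)\,e^{-\tau\omega}\,n_F(\epsilon)\big[1-n_F(\epsilon+\omega)\big].$$

Here the symbols include their corrections of order $1/K$, and $\omega=\epsilon(k+q)-\epsilon(k)=v\cdot q+O((1+q^2)/K)$.

The thermal factor is at most $\min(1,e^{-\beta(|\epsilon|-|\omega|)})$, so (A1) applies with a constant polynomial in $q$. Using $\int dE\,n_F(E)[1-n_F(E+\omega)]=\omega/(1-e^{-\beta\omega})$, we find

$$\Pi_K=\Pi+O(1/K), \tag{A3}$$

uniformly in $\tau$ and in the centers. On the other hand, $\Pi$ decays rapidly with the distance between the centers, and (A2) bounds $\Pi_K$. The geometric mean of the two estimates is

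$$|\Pi_K-\Pi|\leq CK^{-1/2}\zeta(\tau)(1+|x-x'|)^{-d-1}. \tag{A4}$$

## Appendix B: The free gas in a field of arbitrary strength

We prove (3.3) separately for moderate and for strong fields. The first part is a nonperturbative form of the cancellation of loops [5]. The second uses coherent states in the manner of Berezin and Lieb [21].

Write $-n_F'(E)=\int dt\,\hat n(t)e^{itE}$, where $\hat n$ is a Schwartz function and $2\pi\hat n(0)=1$. With $h_s=\epsilon+sAG$, Taylor's formula gives exactly

$$P(AG)=A^2\int_0^1(1-s)\,ds\int_0^1ds'\int dt\,\hat n(t)\,\mathrm{tr}\big[Ge^{is'th_s}Ge^{i(1-s')th_s}\big]. \tag{B1}$$

At fixed $K$ and bounded $A$, the trace tends to its value on the infinite lattice as $L\to\infty$, and we evaluate it there.

Let $G_t=e^{it\epsilon}Ge^{-it\epsilon}$ and $\mathcal V_t=e^{ith_s}e^{-it\epsilon}$, so that $\partial_t\mathcal V_t=isA\mathcal V_tG_t$. The trace in (B1) is $\mathrm{tr}\,O_te^{it\epsilon}$, with

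$$O_t=G\,\mathcal V_{s't}\,G_{s't}\,\mathcal V_{s't}^\dagger\,\mathcal V_t .$$

The free evolution multiplies $\hat g(q,p)$ by $e^{it\omega}$. Hence $G_t$ is local, with seminorms polynomial in $t$.

The derivation $\mathfrak d=-iK[x,\cdot]$ acts on symbols as $\nabla_p$. By Duhamel's formula and unitarity, each $\mathfrak d^j\partial_t^l\mathcal V_t$ is bounded in norm by a polynomial in $A$ and $t$. Taking the first factor of $O_t$ in trace norm, $K^{-d}\|\mathfrak d^j\partial_t^lO_t\|_1$ obeys a bound of the same kind.

Define $b_t(p)$ by requiring $\mathrm{tr}\,O_t\phi(k/K)=\int b_t\,\phi\,d^dk/(2\pi)^d$ for all functions $\phi$. Then $\|b_t\|_{L^1}\leq CK^{-d}\|O_t\|_1$, and $\nabla_pb_t$ corresponds to $\mathfrak dO_t$. By Sobolev's inequality, every derivative of $b_t$ in $p$ and $t$ is bounded pointwise by a polynomial in $A$ and $t$.

We can therefore apply (A1) to $\Psi(E,p)=\int dt\,\hat n(t)e^{itE}b_t(p)$. Its integral over $E$ is $b_0(p)=\int g^2dx+O(1/K)$. Thus, for some integer $j_0$,

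$$P(AG)=\tfrac12NA^2\big[\|g\|_{\mathfrak h}^2+O((1+A)^{j_0}/K)\big]. \tag{B2}$$

This proves (3.3) for $A\leq\lambda^2$, where $\lambda=K^{1/(4j_0)}$.

For stronger fields we use $|P(G_1)-P(G_2)|\leq\|G_1-G_2\|_1$, which follows by differentiating (3.1). It gives $P(AG)\leq CAK^d$, and this settles $A\geq K^2$. There remains the range $\lambda^2\leq A\leq K^2$.

Let $\phi_0$ be a real Schwartz function whose Fourier transform is supported in the unit ball. Let $\phi$ be $\phi_0(\lambda x)$, periodized and normalized on the lattice. The states $|x,k\rangle=e^{ik\cdot(\cdot)}\phi(\cdot-x)$ resolve the identity with weight $1/(K^dV)$. Define

$$\mathrm{Op}^+b=\frac1{K^dV}\sum_{x,k}b(x,k/K)\,|x,k\rangle\langle x,k| .$$

As $L\to\infty$, its coefficients in the sense of (2.3) become $\sum_{x'}b_l(x-x')\phi(x')\phi(x'+l/K)$. Hence $\lambda(\mathrm{Op}^+b-\mathrm{Op}\,b)$ is local.

Subtract $\mathrm{Op}^+g$ from $G$, and repeat with the remainder, $4j_0$ times in all. This produces a real symbol $b=g+O(1/\lambda)$ with $\|G-\mathrm{Op}^+b\|_1\leq CN$. So we may replace $G$ by $\mathrm{Op}^+b$ at a cost $CNA$.

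The variational principle reads

$$P(G)=\sup_{0\leq\gamma'\leq1}\big[-\mathrm{tr}\,G(\gamma'-\gamma)-TS(\gamma'|\gamma)-TS(1-\gamma'|1-\gamma)\big].$$

The relative entropies do not increase when $\gamma'$ and $\gamma$ are replaced by their expectations in the coherent states. We may then optimize at each point of phase space separately. With $\bar n=\langle x,k|\gamma|x,k\rangle$, this gives

$$P(A\,\mathrm{Op}^+b)\leq\frac1{K^dV}\sum_{x,k}I\big(Ab(x,p)\big),\qquad I(h)=T\ln(1-\bar n+\bar ne^{-\beta h})+h\bar n . \tag{B3}$$

Let $E=Ke(p)\geq0$; the case $E<0$ follows by exchanging particles and holes. Because $\phi$ contains only momenta below $\lambda$, we have $\bar n\leq\Theta(E)$, where $\Theta(E)=\min(1,e^{-\beta(|E|-C\lambda)})$.

For $h\geq0$ we have $I\leq h\bar n$. For $h<0$ we have $I\leq\int_0^{|h|}\min(1,\bar ne^{\beta t})\,dt$. If $h_*=A\sup_p|b(x,p)|$, both cases are covered by

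$$I(h)\leq(-h-E)_++h_*\Theta(E)+\int_0^{h_*}\Theta(E-t)\,dt . \tag{B4}$$

Now integrate over $k$, on both sides of the Fermi surface. The first term gives $NK^2P_0(Ab/K)$. The set $|E|\leq t$ has volume at most $CNt$, so the second term gives at most $CN\lambda h_*$.

The third term is bounded by $C\min(h_*,\lambda)$ and decays exponentially for $E>h_*+C\lambda$. It too gives at most $CN\lambda h_*$.

The sum over $x$ is a Riemann sum, and (3.2) yields

$$P(AG)\leq\tfrac12NA^2\big(\|b\|_*^2+o(1)\big)+CN\lambda A . \tag{B5}$$

Since $A\geq\lambda^2$ and $\|b-g\|_*\to0$, this completes the proof of (3.3).

## Appendix C: The cell function

From (4.2), $|\nabla Y|\leq(C_m/r)(\delta+Y)$, and all higher derivatives are bounded by $C(1+Y)$. Also $1+Y(x')\leq C(1+Y(x))(1+|x-x'|)^{2m}$. These bounds are uniform in $L$, and they give (a) when $r$ is large.

As $L\to\infty$, the volume of $\{Y\leq t\}$ tends to $t^{d/2m}V_1$, where $V_1$ is the limiting volume at $t=1$. Therefore, in this limit,

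$$|\mathcal C|=m^{-d/2m}V_1,\qquad\int w\leq V_1\int_0^\infty\frac{t^{d/2m}\,dt}{(1+t)^2}.$$

Both coefficients of $V_1$ tend to one as $m\to\infty$. Since $w\geq1-2\delta$ on $\mathcal C$, property (b) follows.

For (c), write $Y=\sum_i(X_i^m)^\dagger X_i^m$ with

$$X_i=\frac L{2\pi r}\big(e^{2\pi i(x_i-z_i)/L}-1\big).$$

The commutator of $X_i$ with a function of $k$ is $1/r$ times a difference quotient of that function, multiplied by a unitary shift. All derivatives of $\ln\Gamma(k)$ of order one and higher are bounded uniformly in $K$. Leibniz's rule thus gives

$$\Gamma^{\pm1/2}X_i^m\Gamma^{\mp1/2}=X_i^m+\frac1r\sum_{l<m}O_l^\pm X_i^l,\qquad\|O_l^\pm\|\leq C_m . \tag{C1}$$

Using $\|X_i^l\phi\|\leq\|\phi\|+\|X_i^m\phi\|$, we obtain

$$\mathrm{Re}\,\Gamma^{1/2}Y\Gamma^{-1/2}\geq Y-\frac{C_m}r(1+Y)\geq-\delta$$

for $r\geq C_m/\delta$. This is (c).

## Appendix D: Bounds on time-ordered products

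Call an operator *regular* if it is an absolutely convergent sum or integral of products of a bounded number of factors $M$, $e^{i\Phi}$, $\psi(\phi)$ and $\psi^\dagger(\phi)$, with $\|\phi\|\leq1$. Regular operators are uniformly bounded. By (3.5),

$$\dot\Phi(G)\equiv[H,\Phi(G)]=\Phi([\epsilon,G])+\int_\alpha\Phi_\alpha\circ[\Phi_\alpha,\Phi(G)]. \tag{D1}$$

The commutator under the integral is an operator $M$ which decays rapidly with the distance between the centers.

The commutator of a field $\Phi$ with a regular operator, with another field, or with $\dot\Phi'$ is regular. For exponentials this follows from Duhamel's formula. For $\dot\Phi'$ it follows from (3.5), because $\Lambda^{-1}\Phi_\alpha$ is an operator $M$ plus a bounded constant.

Call a number-conserving operator $O$ *tame* if $|\langle O\rangle_\sigma|\leq C[1+S(\sigma|\rho)]$ for all $\sigma$. By (4.1) and the Schwarz inequality, $\Phi$ and $\dot\Phi$ are tame. So are bounded operators. For hermitian tame $O$ and small real $c$, the variational principle gives

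$$\mathrm{Tr}\,e^{-\beta(H-cO)}\leq C\,\mathrm{Tr}\,e^{-\beta H}. \tag{D2}$$

Take tame operators $O_i$, bounded functions $h_i(\tau)$, and bounded operators $B_j$ at fixed times. Consider the entire function

$$Z(c)=\mathrm{Tr}\,\mathcal T\Big\{e^{-\int_0^\beta d\tau\,[H-\sum_ic_ih_i(\tau)O_i]}\prod_jB_j\Big\}.$$

Use Trotter's formula, Hölder's inequality, and the bound $\|e^O\|_s\leq\|e^{\mathrm{Re}\,O}\|_s$, valid for all Schatten norms [22]. Together with (D2), they give $|Z(c)|\leq C\,\mathrm{Tr}\,e^{-\beta H}$ in a fixed complex neighborhood of $c=0$.

Cauchy's formula then bounds every time-ordered average of *smeared* tame operators $\int h_i(\tau)O_i(\tau)\,d\tau$ and of bounded operators at sharp times.

Fields at sharp times are removed one by one. Let $\mathcal F(\tau)=\langle\mathcal T\Phi(\tau)X\rangle$, where $X$ contains the other factors. This function is periodic and piecewise smooth. Therefore

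$$\mathcal F(\tau_1)=T\int_0^\beta\mathcal F(\tau)\,d\tau+\int\mathrm{saw}(\tau-\tau_1)\,d\mathcal F(\tau), \tag{D3}$$

with a bounded sawtooth function. The first term contains a smeared $\Phi$. The continuous part of $d\mathcal F$ contains a smeared $\dot\Phi$. Each jump replaces one factor of $X$, sharp or smeared, by its commutator with $\Phi$, which is regular.

Every term thus has fewer sharp fields, and induction proves the boundedness stated in Sec. V.

Finally, a time derivative replaces $\Phi$ by (D1), and $e^{i\Phi}$ by $i\int_0^1ds\,e^{is\Phi}\dot\Phi\,e^{i(1-s)\Phi}$. Both are covered by the bound just proved. This gives the Lipschitz property.
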